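\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{crr}{Corollary}
\newtheorem*{thmi}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem*{defi}{Definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\def\C{\mathbf{C}}
\def\D{\mathbf{D}}
\def\CC{\mathcal{C}}
\def\HH{\mathcal{H}}
\def\PP{\mathcal{P}}
\def\UU{\mathcal{U}}
\def\VV{\mathcal{V}}
\def\XX{\mathcal{X}}
\def\la{\lambda}
\def\ol{\overline}
\def\wh{\widehat}
\def\wt{\widetilde}
\DeclareMathOperator{\modu}{mod}

\begin{document}
\title{\bf Boundaries of hyperbolic components in one-parameter families of polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Faught, Roesch and Wang showed that the bounded hyperbolic components are Jordan disks in certain slices of polynomials with a single free critical point. We consider an arbitrary holomorphic family of polynomials over a Riemann surface, in any degree and with any number of active critical points. We prove that the boundary of a hyperbolic component of the connectedness locus is locally connected, unless it contains a continuum along which two critical points of the same basin bifurcate independently. This covers every algebraic curve containing infinitely many postcritically finite polynomials. On the curves of degree $d$ polynomials with $d-2$ periodic critical points, we deduce that all bounded hyperbolic components are Jordan disks, whatever the degree and the periods.
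\end{abstract}

\section*{Introduction}

Milnor \cite{M3} proposed to study cubic polynomials through the curves $\mathcal S_n$ on which one critical point has period $n$. Faught \cite{F} and Roesch \cite{R} proved that the bounded hyperbolic components of $\mathcal S_1$ are Jordan disks. Roesch's theorem holds in every degree $d\ge3$ for the family
\[
z\longmapsto z^{d-1}\Bigl(z+\frac{d\,a}{d-1}\Bigr),\qquad a\in\C. \tag{$*$}
\]
Wang \cite{W} obtained the same conclusion for all the cubic curves $\mathcal S_n$, and suggested that his method could serve as a model for other curves defined by critical relations. On varieties defined by periodic critical relations, Cao, Wang and Yin \cite{CWY1} settled the case of capture components, whose boundary maps are semi-hyperbolic. For components of the full space of polynomials, see \cite{CWY2,GWW}.

Here we impose no critical relation. Let $\Lambda$ be a connected, non-compact Riemann surface. Let $(f_\la)_{\la\in\Lambda}$ be a holomorphic family of monic polynomials of degree $d\geq 2$, whose critical points are holomorphic functions $c_1,\dots,c_{d-1}$ of $\la$. (Any family takes this form on a finite branched cover of its parameter space.) For a critical point $c$, let $E_c$ be the open set of parameters for which the orbit of $c(\la)$ tends to infinity. We call $c$ \emph{active} at the points of $\partial E_c$. The \emph{connectedness locus} is $\CC=\Lambda\setminus\bigcup E_c$. Throughout, $\HH$ is a connected component of the set of hyperbolic parameters, and $\HH\subset\CC$. A \emph{Jordan disk} is the interior of an embedded closed disk.

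\subsection*{Local connectivity in a general family}

For $\la\in\HH$ every critical point is attracted by a cycle. We call it \emph{inner} if it lies in the immediate basin of that cycle.

\begin{defi}
A parameter $\la_0\in\partial\HH$ is a \emph{corner} if there are two critical points $c,c'$, attracted in $\HH$ by the same cycle, such that $c'$ is inner, $c'$ is active at $\la_0$, and $E_c\setminus E_{c'}$ accumulates at $\la_0$.
\end{defi}

So at a corner two critical points of one basin are both active, and they do not escape together. The corners form a closed set.

\begin{thm}\label{t:main}
If the set of corners of $\HH$ is totally disconnected (for instance empty or countable), then $\partial\HH$ is locally connected. If moreover $\Lambda$ is simply connected and $\HH$ is relatively compact, then $\HH$ is a Jordan disk.
\end{thm}

This follows from a more precise local statement.

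\begin{thm}\label{t:local}
Let $D\subset\Lambda$ be a Jordan disk, and suppose that the corners lying in some neighbourhood of $\ol D$ form a totally disconnected set. Then every component of $\HH\cap D$ is a Jordan disk, and each compact subset of $D$ meets only finitely many of these components.
\end{thm}

Without an assumption on $\Lambda$ the boundary need not be a Jordan curve. Indeed, pull back the family $(*)$ by a double cover branched at $0$ and at a boundary point of the component containing $0$. The resulting component has no corner, and its boundary touches itself.

It is natural to expect that $\partial\HH$ is locally connected in every family. We do not prove this: the case where $\partial\HH$ contains a continuum of corners remains open. We know no family in which that case occurs.

\subsection*{Families to which the theorem applies}

\begin{crr}\label{c:ex}
The boundary $\partial\HH$ is locally connected in each of the following situations.
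\begin{enumerate}
\item The family is algebraic, non-isotrivial, and contains infinitely many postcritically finite parameters.
\item Every $f_\la$ has at least $d-2$ attracting cycles in $\C$. This includes the cubic curves $\mathrm{Per}_n(\mu)$ with $|\mu|<1$.
\item The inner critical points are periodic. The other critical points are arbitrary.
\item The degree is $3$, and $\partial\HH$ contains no arc along which a cycle is indifferent.
\end{enumerate}
\end{crr}

\subsection*{Curves with periodic critical points}

\begin{thm}\label{t:per}
Let $d\ge3$ and $n_1,\dots,n_{d-2}\ge1$. In the space of monic centred polynomials of degree $d$ with marked critical points, consider the curve
\[
f^{n_j}(c_j)=c_j,\qquad 1\le j\le d-2,
\]
and let $\Lambda$ be the normalization of one of its irreducible components. Then every hyperbolic component $\HH\subset\CC$ is a Jordan disk.
\end{thm}

The case where $c_1=\dots=c_{d-2}$ is fixed is the main theorem of \cite{R}, and the case $d=3$ is that of \cite{W}.

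\subsection*{Plan of the article}

Section~\ref{s:gen} discards a countable set of boundary parameters and isolates the part of the dynamics attached to one Fatou component. Section~\ref{s:puz} builds a puzzle there, of the type used in \cite{R,RY,CWY2}, and shows that it is not renormalizable. Section~\ref{s:rig} proves that a nest of para-puzzle pieces contains only countably many points of $\partial\HH$. As in \cite{W}, rigidity replaces the comparison of moduli made in \cite{R}. In a general family, however, equal combinatorics does not force equal parameters. We show instead that it is an analytic condition, adapting an idea which goes back to the study of hybrid classes in \cite{DH2}. Section~\ref{s:lc} shows that a failure of local connectivity would put a whole continuum of $\partial\HH$ in the closure of such a nest. Section~\ref{s:per} proves Theorem~\ref{t:per}. The appendix states the rigidity theorem for box mappings, which is our main external input.

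\section{The parameter surface and the dynamical plane}\label{s:gen}

\subsection{Escape loci and ordinary parameters}

We refer to \cite{M1} for the basic theory. Let $G_\la$ be the Green function of the filled Julia set $K_\la$. We use the notation $E_w$ and the word ``active'' for any point $w(\la)$ depending holomorphically on $\la$. Outside $\ol{E_w}$ the iterates of $w$ form a normal family.

\begin{lemma}\label{l:max}
No component of $E_c$ is relatively compact in $\Lambda$. At every point of $\partial\HH$ some critical point is active.
\end{lemma}

\begin{proof}
The continuous function $G_\la(c(\la))$ is positive and harmonic on $E_c$, and vanishes on $\partial E_c$. So the first assertion is the maximum principle. A parameter with no active critical point is stable, and the hyperbolic parameters form an open and closed subset of the stable ones \cite[Chapter 4]{Mc}.
\end{proof}

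\begin{definition}
A parameter $\la_0\in\partial\HH$ is \emph{ordinary} if $f_{\la_0}$ has no parabolic cycle, no critical orbit of $f_{\la_0}$ lands on a repelling cycle, and for each $q$ the distinct critical points of $f_\la^q$ are given near $\la_0$ by holomorphic functions with disjoint graphs.
\end{definition}

\begin{lemma}\label{l:ord}
All but countably many points of $\partial\HH$ are ordinary.
\end{lemma}

\begin{proof}
The discriminant of $f_\la^n(z)-z$ does not vanish on $\HH$, so its zeros are isolated. A relation $f_\la^{k+n}(c)=f_\la^k(c)$ either has isolated solutions or holds identically. In the second case the cycle is attracting on $\HH$, hence not repelling on $\partial\HH$. For each $q$, the last condition fails only on a discrete set.
\end{proof}

At an ordinary parameter, every external ray of rational angle lands at a point whose orbit reaches a repelling cycle and contains no critical point. Such a ray is \emph{stable}: its closure moves holomorphically near $\la_0$, and it lands at the analytic continuation of that preperiodic point \cite{DH1}. In particular, two given rational rays land together at $\la_0$ if and only if they do so at nearby parameters.

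\subsection{Isolating a Fatou component}\label{s:cut}

Fix an ordinary parameter $\la_0$ and a critical point $c$ which is active at $\la_0$. Over $\HH$ the Julia set and the external rays locally move holomorphically, and the critical points follow their Fatou components. So there are integers $l,q$ such that, for all $\la\in\HH$, the point
\[
a(\la)=f_\la^l(c(\la))
\]
lies in a Fatou component $B_\la$ which is fixed by $g_\la=f_\la^q$. We omit the parameter when it is $\la_0$. The letter $D$ denotes a disk around $\la_0$, which will be shrunk finitely many times. The following construction is close to one in \cite[\S2]{CWY2}.

\begin{lemma}\label{l:cut}
For $\la\in D$ there are a Jordan disk $\Omega_\la$ and a fixed point $p(\la)\in\Omega_\la$ of $g_\la$, holomorphic in $\la$, with the following properties.
\begin{enumerate}
\item The curve $\partial\Omega_\la$ moves holomorphically. It consists of arcs of $\{G_\la=1\}$ and arcs of rational external rays with their landing points, and $g_\la(\partial\Omega_\la)\subset\partial\Omega_\la\cup\{G_\la>1\}$.
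\item If $\la\in\HH\cap D$, then $p(\la)\in B_\la\subset\Omega_\la$, and all critical points of $g_\la$ in $\Omega_\la$ lie in $B_\la$.
\item If $x\ne p$ is fixed by $g^m$ and its $g$-orbit lies in $\ol\Omega$, then $x$ is repelling and is the landing point of an external ray fixed by $g^m$.
\end{enumerate}
\end{lemma}

\begin{proof}
First let $\la\in\HH$, so that $K_\la$ is locally connected and $B_\la$ is a Jordan disk. If several rays land at $x\in\partial B_\la$, the two which are adjacent to $B_\la$ bound an open sector $W_x$ disjoint from $B_\la$. These sectors cover $K_\la\setminus\ol{B_\la}$. Since $x$ is not critical, $g_\la$ sends $\partial W_x$ to $\partial W_{g_\la(x)}$. If $W_x$ contains no critical point of $g_\la$, it is mapped homeomorphically onto $W_{g_\la(x)}$ and its angular width is multiplied by $d^q$. This cannot go on forever. Hence the orbit of $x$ returns infinitely often to the finite set of roots of critical sectors, and the union $Z$ of the orbits of these roots is finite. Put
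\[
\Omega_\la=\{G_\la<1\}\setminus\bigcup_{x\in Z}\ol{W_x}.
\]
The critical points in $\Omega_\la$ lie in $B_\la$, and every orbit contained in $\ol{\Omega_\la}$ lies in $\ol{B_\la}$. The rays involved have rational angles which do not depend on $\la\in\HH$. By stability the same angles define $\Omega_\la$ for all $\la\in D$, and (1) holds.

Choose $\la_n\in\HH$ tending to $\la_0$ such that the attracting fixed points in $B_{\la_n}$ converge. The limit $p\in\ol\Omega$ is not repelling, so it lies in $\Omega$. It is not parabolic, so it has a holomorphic continuation $p(\la)$.

Let $x$ be as in (3). Its orbit lies either in $\Omega$ or on $\partial\Omega$. In both cases the orbit of its continuation $x(\la_n)$ lies in $\ol{\Omega_{\la_n}}$ for large $n$. So $x(\la_n)\in\partial B_{\la_n}$. A ray landing at this point and adjacent to $B_{\la_n}$ is fixed by $g_{\la_n}^m$, and after passing to a subsequence its angle is constant. By stability the ray with this angle lands at $x$ for the parameter $\la_0$, and $x$ is repelling. This is (3).

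In particular, the fixed points in $\ol{\Omega_\la}$ other than $p(\la)$ are repelling on $D$. This completes the proof of (2).
\end{proof}

\begin{remark}\label{r:w}
Let $w(\la)$ be a critical point of $g_\la$ in $\Omega_\la$. Then $f_\la^j(w(\la))=c'(\la)$ identically on $D$, for some $j<q$ and some critical point $c'$. By (2), $c'$ is inner and is attracted in $\HH$ by the same cycle as $c$. Therefore, \emph{if $\la_0$ is not a corner and $w$ is active at $\la_0$, then $E_c\cap D\subset E_w$} for small $D$.

Now let $w$ be such a critical point, or the point $a$. Its orbit tends to $p(\la)$ for $\la\in\HH\cap D$. If $w$ is not active at some $\la_1\in\partial\HH\cap D$, then by normality its orbit tends to $p(\la)$ for all $\la$ near $\la_1$.
\end{remark}

\section{Puzzles and para-puzzles}\label{s:puz}

We keep the notation of \S\ref{s:cut}. In this section and the next one \emph{we assume that $p$ is attracting at $\la_0$}. No assumption on corners is made.

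\subsection{The graph}

The immediate basin $B$ of $p$ under $g$ is contained in $\Omega$, and it is a Jordan disk by \cite{RY}. In a Riemann coordinate centred at $p$, the map $g|_B$ is a Blaschke product. Let $\Delta\Subset B$ be a round disk about $p$ in this coordinate, large enough to contain every point of $B$ which lies on a critical orbit. Then $g(\ol\Delta)\subset\Delta$. On $\ol B\setminus\Delta$ the map $g$ is topologically conjugate to a power map: choose a smooth conjugacy on a fundamental annulus and pull it back. The radial segments give arcs from $\partial\Delta$ to $\partial B$, which we call \emph{internal rays}.

Choose a cycle of internal rays of period at least $2$ whose endpoints are not on $\partial\Omega$. By Lemma~\ref{l:cut}(3), a cycle of external rays of the same period lands at these endpoints. Let $\Gamma$ be the union of $\partial\Omega$, $\partial\Delta$ and the parts of these rays in $\ol\Omega$, and put
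\[
X_0=\Omega\setminus(\Delta\cup\Gamma),\qquad X_n=\bigcap_{k=0}^n g^{-k}(X_0),\qquad \Gamma_n=\bigcup_{k=0}^n\partial X_k .
\]
The \emph{vertices} are the points of $\Gamma$ in the Julia set. They form a finite forward invariant set and fall on repelling cycles. Every other point of $\Gamma$ is eventually mapped out of $\ol{X_0}$. The set $\Gamma\cup\Delta\cup\{G>1\}$ is forward invariant, and no critical orbit meets $\Gamma$.

The \emph{pieces of depth $n$} are the components of $X_n$. By the properties just listed they are Jordan disks, any two pieces are nested or disjoint, and a piece of depth $n+1$ is a component of the preimage of a piece of depth $n$. We write $P_n(z)$ for the piece of depth $n$ containing $z$. A piece is \emph{critical} if it contains a critical point of $g$. A \emph{nest} is a decreasing sequence of pieces $(P_n)$, with $P_n$ of depth $n$.

Let $C$ be the set of critical points of $g$ in $\Omega$ which are not attracted by $p$, and let $C^*=C\cup\{a\}$. The point $a$ is not attracted by $p$ either, since it is active. By Lemma~\ref{l:cut}(2) the orbits of the points of $C^*$ stay in $\ol\Omega$, hence in $X_0$.

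\subsection{Motion of the graph and para-puzzle pieces}

For small $D$ the graph has a holomorphic motion $\Gamma(\la)$ which respects the dynamics. For the external part this is stability. For the internal part, keep $\partial\Delta$ fixed, move a fundamental segment of each ray so that its ends stay on $\partial\Delta$ and $g_\la^{-1}(\partial\Delta)$, and pull back. As for external rays, the pull-backs converge to the continuation of the repelling cycle. This defines $X_n(\la)$ and $\Gamma_n(\la)$. We take $D$ so small that the critical points in $\Omega$ which are attracted by $p$ remain attracted, with orbits disjoint from $\Gamma(\la)$.

\begin{definition}
The \emph{para-puzzle piece} $\PP_n$ is the component containing $\la_0$ of the open set
\[
\{\la\in D\mid w(\la)\in X_n(\la)\text{ for all }w\in C^*\}.
\]
We put $\PP_\infty=\bigcap_n\PP_n$.
\end{definition}

Along a path in $\PP_n$ no critical point meets $\Gamma_n(\la)$. So the motion lifts along the path to all pieces of depth at most $n$, and each $w(\la)$, $w\in C^*$, stays in the continuation of its piece.

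\subsection{Absence of renormalization}

We first thicken the pieces, in the manner of \cite{M2}.

\begin{lemma}\label{l:thick}
Let $\la\in\PP_\infty$ and $N\ge0$. For every large $m$, the pieces $P$ of depth $N$ of $g_\la$ have simply connected neighbourhoods $\wh P\supset\ol P$ with the following property. Let $Q\subset P$ be a piece of depth $N+m$, let $P'=g_\la^m(Q)$, and let $\wh Q$ be the component of $g_\la^{-m}(\wh{P'})$ containing $Q$. Then $\wh Q\Subset\wh P$, and $g_\la^m$ has the same degree on $\wh Q$ as on $Q$.
\end{lemma}

\begin{proof}
We omit $\la$. A point of $\Gamma_N\cap\ol{X_{N+m}}$ has its iterates of orders $N,\dots,N+m$ on $\Gamma$. So all but a bounded number of them lie in any prescribed neighbourhood of the vertices. The vertices fall on repelling cycles and $g'$ does not vanish on $\Gamma_N$. Hence $|(g^m)'|>2$ on $\Gamma_N\cap\ol{X_{N+m}}$ for large $m$, and in particular on $\partial Q\cap\partial P$.

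Let $P_\epsilon$ be the $\epsilon$-neighbourhood of $P$, and let $Q^\epsilon$ be the component of $g^{-m}(P'_\epsilon)$ containing $Q$. There is no critical point of $g^m$ on $\partial Q$. So for small $\epsilon$, each point of $Q^\epsilon\setminus Q$ is obtained by applying the local inverse of $g^m$ at some $z\in\partial Q$ to a point within $\epsilon$ of $g^m(z)$. If $z$ is close to $\partial P$, the result is within $\epsilon/2$ of $z$. Otherwise it lies in $P$. Thus $Q^\epsilon\subset P_{\epsilon/2}$.

Let $\wh P$ be $P_\epsilon$ with its holes filled in. Then $\wh Q$ is $Q^\epsilon$ with its holes filled in, so $\wh Q\Subset\wh P$. As $\epsilon\to0$ the set $\wh Q$ decreases to $\ol Q$, which gives the equality of degrees.
\end{proof}

\begin{corollary}\label{c:area}
For $\la\in\PP_\infty$, the set $Y_N(\la)$ of points whose whole orbit lies in non-critical pieces of depth $N$ has zero area.
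\end{corollary}

\begin{proof}
Along such an orbit the inverse branches $\wh{P'}\to\wh Q\Subset\wh P$ are univalent, and they belong to a finite family. So their compositions contract uniformly, with bounded distortion on compact sets. Each $\ol P$ meets the basin of infinity. Hence $Y_N(\la)$ has no density point.
\end{proof}

We return to the parameter $\la_0$. A nest is \emph{periodic} if for some $k\ge1$ we have $g^k(P_{n+k})=P_n$ for all $n$.

\begin{lemma}\label{l:nonren}
For every periodic nest, $K'=\bigcap\ol{P_n}$ is a single point.
\end{lemma}

\begin{proof}
The degree of $g^k\colon P_{n+k}\to P_n$ does not increase with $n$, so it is constant for $n\ge N$. Apply Lemma~\ref{l:thick} with $m$ a multiple of $k$. We obtain a proper map $g^m\colon\wh{P_{N+m}}\to\wh{P_N}$ of some degree $e$, whose domain is relatively compact in its range, and under which $K'$ is totally invariant. If $e=1$, then $K'$ is a point by the Schwarz lemma.

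Suppose that $e\ge2$. By Lemma~\ref{l:cut}(3), $K'$ is not a superattracting fixed point. Being a totally invariant full continuum, it is then the filled Julia set of this polynomial-like map. By Lemma~\ref{l:cut}(3) again, the $e$ fixed points are repelling, hence distinct, and each is the end of an invariant arc outside $K'$. Straighten the map to a polynomial of degree $e$ \cite{DH2}. By Lindel\"of's theorem each of the $e$ invariant arcs gives a fixed external ray with the same landing point. But there are only $e-1$ fixed rays.
\end{proof}

In particular the nest of a point of $C$ is not periodic, since that point would be a periodic critical point, contrary to Lemma~\ref{l:cut}(3).

\begin{lemma}\label{l:ann}
Let $w\in C$. There is $m\ge1$ such that $\ol{P_{n+m}(w)}\subset P_n(w)$ for infinitely many $n$.
\end{lemma}

\begin{proof}
Every iterate of $g$ is injective near a vertex, so a vertex lies on the boundary of a bounded number of pieces of each depth. Hence only finitely many nests have a vertex in $\bigcap\ol{P_n}$. The map $g$ sends this finite set of nests into itself, so by Lemma~\ref{l:nonren} they all shrink to points.

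Let $O$ be a neighbourhood of the set of vertices. For large $m$, every piece of depth $m$ whose closure meets $\Gamma$ lies in $O$. Otherwise K\"onig's lemma gives a nest of pieces, not contained in $O$, whose closures meet $\Gamma$. A point of $\Gamma\cap\bigcap\ol{P_n}$ is a vertex, and this contradicts the first paragraph.

The orbit of $w$ never lands on a vertex, and the vertices fall on repelling cycles. So if $O$ is small, $g^n(w)\notin O$ for infinitely many $n$. For these $n$ we have $\ol{P_m(g^n(w))}\subset P_0(g^n(w))$, and we pull back by $g^n$.
\end{proof}

\section{Rigidity along the boundary}\label{s:rig}

This section is devoted to the following statement.

\begin{proposition}\label{p:rig}
If $D$ is small enough, then $\PP_\infty\cap\partial\HH$ is countable.
\end{proposition}

By Remark~\ref{r:w}, \emph{every $w\in C^*$ is active at every point of $\PP_\infty\cap\partial\HH$.} For $w\in C^*$, let $S(w)$ be the set of $w'\in C$ such that, for each $n$, some iterate $g^k(w)$ with $k\ge1$ lies in $P_n(w')$. If $w'\in S(w)$, then $S(w')\subset S(w)$.

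\subsection{The non-recurrent case}

Suppose that $S(w)=\emptyset$ for some $w\in C^*$. Then $g(w)\in Y_N$ for some $N$. Take $m$ as in Lemma~\ref{l:thick}, and consider the inverse branches $\wh{P'}\to\wh P$ of $g^m$ along the orbit of $g(w)$. There are finitely many of them, and after decreasing $\epsilon$ they extend to neighbourhoods of the closures. So for small $D$ they persist as branches of $g_\la^{-m}$ with relatively compact images, and the continuation of each piece $P$ stays in $\wh P$. Their compositions converge to a holomorphic function $z(\la)$, whose orbit is bounded.

For $\la\in\PP_\infty$ the orbit of $g_\la(w(\la))$ visits the continuations of the same pieces of depth $N+m$. Hence $g_\la(w(\la))=z(\la)$. This equality does not hold identically, because $w$ is active at $\la_0$. So $\PP_\infty$ is countable.

\subsection{A box mapping in the recurrent case}

From now on no $S(w)$ is empty. Let $C_0$ be a minimal one among these sets, so that $S(w)=C_0$ for all $w\in C_0$. Choose $N$ so large that the only critical points in $X_N$ are those of $C$, and that the orbits of the points of $C_0$, starting points included, avoid $P_N(w')$ for all $w'\in C\setminus C_0$. A piece contained in one of these $P_N(w')$ is called \emph{forbidden}.

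Fix $w_0\in C_0$. By Lemma~\ref{l:ann}, and since the nest of $w_0$ is not periodic, there are $m\ge1$ and $n\ge N$ such that
\[
V=P_{n+m}(w_0)\Subset V'=P_n(w_0),\qquad g^k(w_0)\notin V'\quad(1\le k\le m).
\]
Then
\begin{equation}\label{e:nice}
g^k(\partial V)\cap V'=\emptyset\qquad\text{for all }k\ge1 .
\end{equation}
Indeed, for $k\le m$ the set $g^k(\ol V)$ lies in the closure of a piece of depth $n$ other than $V'$. For $k>m$ the set $g^{n+k}(\partial V)$ avoids $X_0$.

A \emph{landing piece} is a piece $L$ such that $g^k(L)=V$ for some $k\ge0$, while $L,\dots,g^{k-1}(L)$ are disjoint from $V$ and not forbidden. A \emph{return piece} is a piece $U\subset V$ such that $g(U)$ is a landing piece. Distinct landing pieces have disjoint closures. For different values of $k$ this follows from \eqref{e:nice}, and for equal values from the absence of critical points on the boundaries. For the same reasons the return pieces have disjoint closures, which lie in $V$.

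Every point of $C_0$ lies in a landing piece. Let $\VV$ be the union of the landing pieces which meet $C_0$; one of them is $V$. Let $\UU$ be the union of $\VV\setminus V$ and of the return pieces. Let $F\colon\UU\to\VV$ be the first return map to $\VV$.

\begin{lemma}\label{l:box}
The map $F$ is a non-renormalizable, dynamically natural box mapping (see the appendix). Its critical set is $C_0$, and $C_0\subset K(F)$. The moduli $\modu(V\setminus\ol U)$, for return pieces $U$, are bounded away from $0$.
\end{lemma}

\begin{proof}
The successive images of a component of $\UU$ are non-critical landing pieces, until one of them is a component of $\VV$. So $F$ is a box mapping with critical set $C_0$. The critical orbits return to $V$ infinitely often and avoid the forbidden pieces, so $C_0\subset K(F)$. The filled Julia set of a renormalization would lie in a periodic nest, which Lemma~\ref{l:nonren} excludes.

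Let $U$ be a return piece, with $g^k(U)=V$. Then $k>m$, so the piece $U'$ of depth $n+k$ containing $U$ lies in $V$, and $g^k(U')=V'$. For $1\le j\le k-m$ the piece $g^j(U')$ has depth at least $n+m$ and contains $g^j(U)$. So it is disjoint from $V$ and not forbidden. If it contains a point $w\in C_0$, then $k-m-j$ is less than the time $w$ needs to reach $V$. Thus a bounded number of the pieces $g^j(U')$, $0\le j<k$, are critical, and the degree of $g^k|_{U'}$ is bounded by a constant $e$. It follows that
\[
\modu(V\setminus\ol U)\ge\modu(U'\setminus\ol U)\ge e^{-1}\modu(V'\setminus\ol V).
\]
This gives (N3), since each orbit in $K(F)$ visits $V$ infinitely often. Condition (N1) holds because each component of $\UU$ is eventually mapped onto $V$. Finally, a point of $K(F)$ whose orbit avoids a puzzle neighbourhood of $C_0$ lies in $Y_{N'}$ for some $N'$. So (N2) follows from Corollary~\ref{c:area}.
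\end{proof}

\subsection{Motion of the box mapping}

\begin{lemma}\label{l:motion}
For small $D$ there are a holomorphic motion $(h_\la)_{\la\in D}$ of the sphere, fixing $\infty$, and box mappings $F_\la\colon h_\la(\UU)\to h_\la(\VV)$ with the following properties. If $F=g^k$ on a component $U$ of $\UU$, then $F_\la=g_\la^k$ on $h_\la(U)$, and $F_\la\circ h_\la=h_\la\circ F$ on $\partial U$. For $\la\in\PP_\infty$ there is a quasiconformal conjugacy $\varphi_\la$ from $F$ to $F_\la$ which equals $h_\la$ on $\VV\setminus\UU$.
\end{lemma}

\begin{proof}
Let $M$ exceed the depths of the components of $\UU$ which meet $C_0$. Shrink $D$ so that $\Gamma_M$ moves holomorphically, respecting the dynamics and meeting no critical point. By S\l odkowski's theorem \cite{Sl}, this motion extends to a motion $h^0$ of the sphere fixing $\infty$. Let $W$ be the union of the non-critical pieces of depth $M$. Define $h^{j+1}=h^0$ outside $W$, and
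\[
h_\la^{j+1}=\bigl(g_\la|_{h^0_\la(Q)}\bigr)^{-1}\circ h_\la^j\circ g
\]
on each piece $Q\subset W$ of depth $M$. Each $h^j$ is a holomorphic motion of the sphere extending that of $\Gamma_M$. The sequence is eventually constant at each point of the dense set $\C\setminus Y_M$. By the $\la$-lemma it converges to a holomorphic motion $h$, and $g_\la\circ h_\la=h_\la\circ g$ on $\ol W$ and on the boundaries of the pieces of depth $1,\dots,M$.

A landing or return piece of depth greater than $M$ lies in $W$. Otherwise it would lie in $P_M(w)$ for some $w\in C_0$, and so it would be strictly contained in the component of $\UU$ containing $w$. This is impossible, as distinct pieces among the return pieces and the landing pieces other than $V$ are disjoint. Hence $g_\la\circ h_\la=h_\la\circ g$ on the boundaries of all these pieces. By the argument principle the maps $F_\la$ are box mappings. Their critical points are the $w(\la)$, $w\in C_0$.

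Let $\la\in\PP_\infty$. For each $n$ we can join $\la_0$ to $\la$ by a path in $\PP_n$. Along it, the critical orbits of the box mapping stay in its domain for a number of steps which tends to infinity with $n$. So $F_\la$ is combinatorially equivalent to $F$ with respect to $h_\la$ (Remark~\ref{r:comb}). In particular it has no periodic critical nest, and it is not renormalizable. It satisfies (N1) and (N3) because $h_\la$ is quasiconformal, and (N2) by Corollary~\ref{c:area} as before. The theorem in the appendix gives $\varphi_\la$.
\end{proof}

\subsection{An analytic condition}

\begin{proof}[End of the proof of Proposition~\ref{p:rig}]
Let $\mathcal B$ be the open unit ball in the space of bounded $F$-invariant Beltrami differentials on $K(F)$. This space has finite dimension. Indeed, $K(F)$ lies in the Julia set of $g$, by Lemma~\ref{l:cut}(3) and the classification of Fatou components. Since $F$ is a first return map, such a differential extends to a $g$-invariant one on the grand orbit of $K(F)$. The invariant Beltrami differentials on the Julia set of a rational map form a finite dimensional space \cite{MS}.

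The Beltrami coefficient $\mu_\la$ of $h_\la$ depends holomorphically on $\la$ \cite{BR}. For $(\la,\xi)\in D\times\mathcal B$ put
\[
\nu_{\la,\xi}=
\begin{cases}
\mu_\la&\text{outside }V,\\
(F^k)^*\mu_\la&\text{on }V\cap F^{-k}(\VV\setminus\UU),\quad k\ge0,\\
\xi&\text{on }V\cap K(F).
\end{cases}
\]
Let $\psi_{\la,\xi}$ be the quasiconformal map with coefficient $\nu_{\la,\xi}$ which agrees with $h_\la$ at $\infty$ and at two chosen points of $\C\setminus V$. It depends holomorphically on $(\la,\xi)$. Let $0=n_0<n_1<\cdots$ be the times at which the $g$-orbit of $w_0$ visits $V$. For $w\in C_0$, consider the analytic set
\[
A_w=\bigl\{(\la,\xi)\in D\times\mathcal B\ \big|\ \psi_{\la,\xi}(g^{n_j}(w_0))=g_\la^{n_j}(w(\la))\text{ for all }j\ge0\bigr\},
\]
and let $\pi$ be the projection to $D$.

We claim that $\PP_\infty\subset\bigcup_w\pi(A_w)$. Given $\la\in\PP_\infty$, glue $\varphi_\la$ on $V$ to $h_\la$ outside $V$. The two maps send each return piece to the same set, and by Lemma~\ref{l:box} the return pieces close to $\partial V$ are small. So the glued map is a homeomorphism. By Rickman's lemma (see \cite{DH2}) it is quasiconformal, with coefficient $\mu_\la$ almost everywhere outside $V\cap\UU$. As $\varphi_\la$ is a conjugacy, its coefficient is $F$-invariant. Hence the glued map is $\psi_{\la,\xi}$ for some $\xi\in\mathcal B$. It sends $w_0$ to a critical point $w(\la)$ of $F_\la$, and the $F$-orbit of $w_0$ in $V$ to the corresponding orbit of $w(\la)$. This proves the claim.

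The set $A_w$ has countably many irreducible components, and on each of them $\pi$ is constant or open. So all but countably many points of $\pi(A_w)$ are interior points. The orbit of $w(\la)$ is bounded for $\la\in\pi(A_w)$, so $w$ is not active at an interior point. But $w$ is active at every point of $\PP_\infty\cap\partial\HH$. This set is therefore countable.
\end{proof}

\section{Local connectivity}\label{s:lc}

\subsection{Channels of escaping parameters}

Fix a Jordan disk $D_0\subset\Lambda$ and a critical point $c$.

\begin{definition}
A parameter $\la_0\in D_0$ is \emph{singular} if, for every neighbourhood $O$ of $\la_0$, the set $E_c\cap O$ meets infinitely many components of $\ol{D_0}\setminus\HH$.
\end{definition}

A singular parameter belongs to $\partial\HH$, and $c$ is active there.

\begin{lemma}\label{l:arcs}
Let $\la_0$ be singular and let $D'\Subset D_0$ be a disk around it. There are arcs $\delta_i\subset E_c\cap\ol{D'}$, lying in distinct components of $\ol{D_0}\setminus\HH$, which start at points tending to $\la_0$ and converge to a non-degenerate continuum $\XX$. Every point of $\XX$ is singular.
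\end{lemma}

\begin{proof}
Choose points of $E_c$ tending to $\la_0$ in distinct components. By Lemma~\ref{l:max} each of them is joined to $\partial D'$ by an arc in $E_c\cap\ol{D'}$. Take a subsequence converging in the Hausdorff topology. Every neighbourhood of a point of the limit meets infinitely many of the arcs.
\end{proof}

\begin{proposition}\label{p:sing}
An ordinary parameter which is not a corner is not singular.
\end{proposition}

\begin{proof}
Suppose that such a parameter $\la_0$ is singular. We use the notation of \S\ref{s:cut}, with $D\subset D_0$. Let $\rho(\la)$ be the multiplier of $p(\la)$. By Lemma~\ref{l:cut}(2) we have $|\rho|<1$ on $\HH\cap D$.

\smallskip\noindent{\it First case: $|\rho(\la_0)|=1$.}
The function $\rho$ is not constant. Choose $D$ so that $\rho$ does not vanish and the set $D^+=\{\la\in D\mid |\rho(\la)|\ge1\}$ is connected.

Consider a critical point $w$ of $g$ in $\Omega$ which is not active at $\la_0$. By Remark~\ref{r:w} its orbit tends to $p(\la)$ throughout $D$. Where $p(\la)$ is repelling, the orbit must land on it. So some relation $g_\la^n(w(\la))=p(\la)$ holds on an uncountable set, hence identically.

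Now let $\la\in D\setminus D^+$. The immediate basin of $p(\la)$ lies in $\Omega_\la$. Since $\rho(\la)\ne0$, it contains a critical point $w(\la)$ with infinite orbit. By the previous paragraph $w$ is active at $\la_0$. As $\la\notin E_w$, Remark~\ref{r:w} gives $\la\notin E_c$. Thus $E_c\cap D$ lies in the connected set $D^+$, which avoids $\HH$. This contradicts the singularity of $\la_0$.

\smallskip\noindent{\it Second case: $|\rho(\la_0)|<1$.}
Take $D$ as in Proposition~\ref{p:rig}, and so small that $E_c\cap D\subset E_w$ for all $w\in C^*$ (Remark~\ref{r:w}). Apply Lemma~\ref{l:arcs} to a disk $D'\Subset D$.

Let $\Gamma^\infty$ be the closure of the part of $\Gamma$ lying in the basin of infinity. Let $h$ be a holomorphic motion of the sphere extending that of $\Gamma$. For $w\in C^*$ and $k\ge0$ put
\[
T_{w,k}=\{\la\in D\mid g_\la^k(w(\la))\in h_\la(\Gamma^\infty)\}.
\]
This set avoids $\HH$. It is the preimage of the finite graph $\Gamma^\infty$ under the map $\la\mapsto h_\la^{-1}(g_\la^k(w(\la)))$. This map is locally quasiregular \cite[IV.3]{DH2}, so it is constant or locally a branched covering, and its value at $\la_0$ is not on $\Gamma$. Hence $T_{w,k}$ is a locally finite graph, and only finitely many of its components meet $\ol{D'}$. Each of them is connected and avoids $\HH$, so it meets at most one of the arcs $\delta_i$.

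Let $\la\in\delta_i\cap\partial\PP_n$. Then $g_\la^k(w(\la))\in\Gamma(\la)$ for some $w\in C^*$ and some $k\le n$. Since $\la\in E_c$, the point $w(\la)$ escapes, and so $\la\in T_{w,k}$. It follows that for each $n$ only finitely many $\delta_i$ meet $\partial\PP_n$. As their starting points tend to $\la_0$, we get $\delta_i\subset\PP_n$ for large $i$. Therefore
\[
\XX\subset\partial\HH\cap\bigcap_n\ol{\PP_n}.
\]
For $\la\in\XX$ the orbits of the points $w(\la)$, $w\in C^*$, stay in $\ol{X_0(\la)}$. So either $\la\in\PP_\infty$, or one of these orbits lands on a vertex. The second alternative is described by countably many analytic equations, none of which holds at $\la_0$. Hence $\PP_\infty\cap\partial\HH$ is uncountable, contrary to Proposition~\ref{p:rig}.
\end{proof}

\begin{corollary}\label{c:compl}
Let $\Lambda'\subset\Lambda$ be an open set in which the corners form a totally disconnected set. Then $\Lambda'\setminus\HH$ is locally connected.
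\end{corollary}

\begin{proof}
Let $\la_*\in\partial\HH\cap\Lambda'$ and let $D_0\Subset\Lambda'$ be a small disk around it. No critical point has a singular parameter in $D_0$. Otherwise Lemma~\ref{l:arcs} gives a non-degenerate continuum of singular parameters. Its points which are not corners form a non-empty relatively open set, which is uncountable. By Lemma~\ref{l:ord} one of them is ordinary, contrary to Proposition~\ref{p:sing}.

So there is a disk $O\subset D_0$ around $\la_*$ such that $O\cap\bigcup E_c$ is covered by finitely many components of $\ol{D_0}\setminus\HH$. Their union is closed, so it contains $O\cap\partial\HH$ by Lemma~\ref{l:max}. Every component of $\ol{D_0}\setminus\HH$ which meets $O$ also meets $O\cap\partial\HH$, since $O$ is connected and meets $\HH$. Thus only finitely many components meet $O$, and the one containing $\la_*$ is a connected neighbourhood of $\la_*$ in $\Lambda\setminus\HH$. Points outside $\ol\HH$ obviously have small connected neighbourhoods too.
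\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem~\ref{t:local}]
Let $U$ be a component of $\HH\cap D$, and let $\gamma\subset\ol U$ be a Jordan curve with at most one point outside $U$. We claim that the disk $O\subset D$ bounded by $\gamma$ lies in $U$. Since $\gamma\subset\CC$, Lemma~\ref{l:max} gives first $O\subset\CC$, and then $O\cap\partial\HH=\emptyset$. As $O$ meets $U$, the claim follows. In particular $U$ is simply connected.

Identify $\ol D$ with a closed round disk in the sphere, and put $K=\partial D\cup(\ol D\setminus\HH)$. The complementary components of $K$ are simply connected, so $K$ is a continuum. It is locally connected at the points of $D$ by Corollary~\ref{c:compl}, and obviously at those of $\partial D\cap\HH$. Given $x\in\partial D\setminus\HH$, take a small connected neighbourhood $Y$ of $x$ in $\Lambda\setminus\HH$, and a small arc $I\subset\partial D$ around $x$ containing $Y\cap\partial D$. Then $I\cup(Y\cap\ol D)$ is a small connected neighbourhood of $x$ in $K$. So $K$ is locally connected.

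By the theorems of Torhorst and Schoenflies \cite[Chapter VI]{Wh}, the complementary components of a locally connected continuum in the sphere have locally connected boundaries, and their diameters tend to $0$. If $\partial U$ were not a Jordan curve, two radii of a Riemann map of $U$ would land at the same point. They would form a curve $\gamma$ with points of $\partial U$ on both sides, contrary to the claim. So $U$ is a Jordan disk.

Finally, $\HH$ is connected. So if $\HH\cap D$ has several components, the closure of each meets $\partial D$. Since their diameters tend to $0$, only finitely many meet a given compact subset of $D$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
By Theorem~\ref{t:local}, near each of its points $\partial\HH$ coincides with a finite union of Jordan curves. So it is locally connected. For the second assertion, apply Theorem~\ref{t:local} to a Jordan disk containing $\ol\HH$.
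\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:ex}]
In case (1) we use a theorem of Favre and Gauthier \cite[Theorem G]{FG}, which gives the following alternative. Either the critical points that are not persistently preperiodic satisfy relations $f^n(c_i)=\sigma(f^m(c_j))$, where $\sigma$ is an affine symmetry of the Julia set. Or, after a base change, the family is the composition of such a symmetry with an iterate of a family of lower degree which again has infinitely many postcritically finite parameters. By induction on the degree, all the non-empty sets $E_c$ coincide. So there is no corner.

In case (2) each attracting cycle attracts a critical point, so at most one critical point is active at any parameter. In case (3) no inner critical point is active. Again there is no corner.

In case (4) both critical points are active at a corner, so no cycle is attracting there. The limit of the attracting cycle of $\HH$ is thus indifferent. This confines the corners to a real analytic curve, in which every non-degenerate continuum contains an arc. So the set of corners is totally disconnected.
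\end{proof}

\section{Curves with periodic critical points}\label{s:per}

We now prove Theorem~\ref{t:per}. Put $c=c_{d-1}$. This is the only critical point which can be active, so there is no corner. The connectedness locus is compact, so $\HH$ is relatively compact.

\subsection{A coordinate on the component}

We use the usual dynamical coordinate $\Phi\colon\HH\to\D$, as in \cite{M3,R,W}. If the cycle attracting $c$ contains none of $c_1,\dots,c_{d-2}$, let $\Phi$ be its multiplier. Otherwise let $v=f_\la^l(c)$, where $l\ge1$ is minimal such that $v$ lies in a periodic Fatou component. Let $\phi_\la$ be a B\"ottcher coordinate at the centre of that component, conjugating the return map to $z^e$, and put $\Phi=\phi_\la(v)^{e-1}$.

The coordinate $\phi_\la$ is defined at $v$. Indeed, the B\"ottcher coordinates along the cycle extend to the whole immediate basin if $c$ is not inner. If $c$ is inner, they extend until a single internal ray reaches $c$, and by then their domain contains $f_\la(c)$. The finitely many parameters for which $c$ belongs to the cycle are removable singularities of $\Phi$. In both cases $\Phi$ is holomorphic. It is proper, because $c$ is not attracted by any attracting cycle when $\la\in\partial\HH$.

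\begin{lemma}\label{l:disk}
There is a conformal isomorphism $\Psi\colon\D\to\HH$ with $\Phi(\Psi(\zeta))=\zeta^k$ for some $k\ge1$. It extends continuously to $\ol\D$.
\end{lemma}

\begin{proof}
Take a generic $\la\in\HH$. Deform $f_\la$ quasiconformally in the basin attracting $c$, using the map $z\mapsto z|z|^s$, $\operatorname{Re}s>-1$, in the K\oe nigs or B\"ottcher coordinate. We obtain a holomorphic map from this half-plane to $\HH$, along which $\Phi$ takes the value $\Phi(\la)|\Phi(\la)|^s$. So the universal covering of $\D\setminus\{0\}$ lifts through $\Phi$. Since $\HH$ is connected, $\Phi$ is unramified over $\D\setminus\{0\}$. This gives $\Psi$.

By Theorem~\ref{t:local} and compactness, $\HH$ is a finite union of connected sets, each contained in a Jordan disk. As $\HH$ is simply connected, it lifts to a relatively compact hyperbolic component of the family pulled back to the universal cover of $\Lambda$. This lift is a Jordan disk by Theorem~\ref{t:main}, and Carath\'eodory's theorem gives the extension.
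\end{proof}

\subsection{Injectivity on the boundary}

\begin{proof}[Proof of Theorem~\ref{t:per}]
Suppose that $\Psi(\zeta)=\Psi(\zeta')=\la_0$ with $|\zeta|=|\zeta'|=1$. We must show that $\zeta=\zeta'$. Put $\la=\Psi(r\zeta)$ and $\la'=\Psi(r\zeta')$, with $r$ close to $1$.

The holomorphic motion over $\HH$ gives a quasiconformal map $\chi$ which conjugates $f_\la$ to $f_{\la'}$ on the closure of the basin of infinity. It is conformal in that basin and tangent to the identity at $\infty$. We shall show that $\chi|_{\partial U}$ extends conformally to $U$ for every bounded Fatou component $U$. By Rickman's lemma this yields a conformal conjugacy, which is the identity because the maps are centred, and which respects the markings. The normalization is injective outside a finite set, so $\la=\la'$ for some $r$, and $\zeta=\zeta'$.

By lifting, it suffices to treat the periodic components and those met by the orbit of $c$. On a cycle of components which does not attract $c$, the map $\chi|_{\partial U}$ is a rotation in B\"ottcher coordinates. There remains the cycle attracting $c$.

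\smallskip\noindent{\it First case: $\Phi$ is the multiplier.}
Let $q$ be the period of the cycle. In the limit, $f_{\la_0}^q$ has fixed points of multipliers $\zeta^k$ and $\zeta'^k$. The map $f_{\la_0}$ has only one infinite critical orbit, hence at most one indifferent cycle \cite{E}. So $\zeta^k=\zeta'^k$. The return maps for $\la$ and $\la'$ are then quadratic Blaschke products with the same multiplier, and so they are conformally conjugate. This conjugacy agrees with $\chi$ on the boundary, because an orientation preserving conjugacy between expanding circle maps of degree $2$ is unique.

\smallskip\noindent{\it Second case: the cycle is superattracting.}
Choose the B\"ottcher coordinates holomorphically near $\la_0$. At $\la_0$ they extend to the whole immediate basin. For all but finitely many periodic angles, the internal ray of $f_{\la_0}$ lands, together with a periodic external ray, at a repelling point outside the orbit of $c$. Each such pair of rays is stable. Two pairs form a closed curve in the sphere, which $v$ does not cross for parameters near $\la_0$.

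The argument of the B\"ottcher coordinate of $v$ is constant along the end of each of the two radii. If the two constants were different, one of the curves above would separate the corresponding internal rays, which is impossible. The moduli are equal as well. So $\phi_{\la'}^{-1}\circ\phi_\la$ sends $v(\la)$ to $v(\la')$. When $c$ is inner, the same reasoning shows that the internal ray reaching $c$ has the same angle for $\la$ and $\la'$.

Consequently $\phi_{\la'}^{-1}\circ\phi_\la$ extends, by successive lifts, to a conformal conjugacy between the immediate basins. It agrees with $\chi$ at the landing point of a stable pair of rays. Two orientation preserving conjugacies between expanding circle maps which agree at one point are equal, so it agrees with $\chi$ on the boundaries. If $c$ is not inner, the conjugacy lifts further along the orbit of $c$, since it sends $v(\la)$ to $v(\la')$. At each step we choose the lift which agrees with $\chi$ on the boundary.
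\end{proof}

\section{Appendix: rigidity of box mappings}

We follow the terminology of \cite{CDKS}. A \emph{box mapping} is a holomorphic map $F\colon\UU\to\VV$ between open sets $\UU\subset\VV\subset\C$, with finitely many critical points, such that:
\begin{itemize}
\item $\VV$ is a finite union of Jordan disks with disjoint closures;
\item each component $V$ of $\VV$ either is a component of $\UU$, or meets $\UU$ in a union of Jordan disks whose closures are disjoint and contained in $V$;
\item $F$ maps each component of $\UU$ properly onto a component of $\VV$.
\end{itemize}
Put $K(F)=\bigcap F^{-n}(\VV)$. The \emph{puzzle pieces} of $F$ are the components of the sets $F^{-n}(\VV)$, and $P^F_n(z)$ is the one of depth $n$ containing $z$. The map is \emph{non-renormalizable} if no iterate has a polynomial-like restriction with connected filled Julia set. It is \emph{dynamically natural} if:
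\begin{itemize}
\item[(N1)] every component of $\UU$ has an iterated image which is not contained in $\UU$;
\item[(N2)] the points of $K(F)$ whose orbit avoids some puzzle neighbourhood of the critical set form a set of zero area;
\item[(N3)] for every $z\in K(F)$ one has $\limsup_k\modu\bigl(P^F_0(F^k(z))\setminus\ol{P^F_1(F^k(z))}\bigr)>0$.
\end{itemize}

We only need maps whose critical points lie in $K(F)$. Mark a point on each component of $\partial\VV$, and join each preimage of a marked point to a marked point by a curve in $\ol\VV\setminus\UU$. Every puzzle piece is joined to $\partial\VV$ by a chain of successive lifts of these curves, and the list of the curves used is an \emph{itinerary} of the piece. Let $H$ be a homeomorphism sending $(\ol\VV,\UU)$ to the corresponding pair for a second box mapping $\wt F$. The two maps are \emph{combinatorially equivalent with respect to $H$} if their critical points correspond in such a way that, at all depths, the pieces visited by corresponding critical orbits have the same itineraries, relative to a system of curves and to its image under $H$.

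\begin{remark}\label{r:comb}
Suppose that for every $n$ the pairs $(F,\mathrm{id})$ and $(\wt F,H)$ are joined by a continuous family $(F_t,H_t)$, where $H_t$ conjugates $F$ to $F_t$ on the boundaries of the components of $\UU$, and the critical orbits stay in $H_t(\UU)$ for $n$ steps. Then the first $n$ lifts of the curves avoid the critical points and vary continuously, so the corresponding itineraries do not change. Hence $F$ and $\wt F$ are combinatorially equivalent with respect to $H$.
\end{remark}

The following theorem is due to Kozlovski and van Strien \cite{KS}, building on \cite{KSS,KL}. We use the form given by Clark, Drach, Kozlovski and van Strien.

\begin{thmi}[{\cite[Theorem 6.1]{CDKS}}]
Let $F\colon\UU\to\VV$ and $\wt F\colon\wt\UU\to\wt\VV$ be non-renormalizable, dynamically natural box mappings. Let $H$ be a quasiconformal homeomorphism of $\C$ with $H(\VV)=\wt\VV$ and $H(\UU)=\wt\UU$, such that $\wt F\circ H=H\circ F$ on the boundary of each component of $\UU$. If $F$ and $\wt F$ are combinatorially equivalent with respect to $H$, then they are conjugate by a quasiconformal map which agrees with $H$ on $\VV\setminus\UU$.
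\end{thmi}

\end{document}
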